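\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}

\title{Codimension formulae for the intersection of fractal sets defined in different bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p_1,\dots,p_d$ be pairwise multiplicatively independent bases, and let $G_i$ be the set of numbers whose base $p_i$ expansion is generic for an ergodic measure of dimension $s_i$. We show that the intersection of arbitrary diffeomorphic images of the $G_i$, over any interval, has Hausdorff and packing dimension $\max\{s_1+\dots+s_d-(d-1),0\}$. Thus the codimension formula holds with no random transformation and no exceptional set. The new part is the lower bound, which complements the upper bounds conjectured by Furstenberg. We also count the integers with given digit statistics in several bases. In particular, the part of $\binom{2n}{n}$ composed of the primes $3$, $5$ and $7$ is $n^{o(1)}$ for infinitely many $n$, an asymptotic form of a conjecture of Graham. Both bounds come from one theorem on the entropy of walks on a torus.
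\end{abstract}

\section{Introduction}

If $d$ subsets of the line are in general position, their codimensions are expected to add, so that
\begin{equation}\label{codim}
\dim(E_1\cap\dots\cap E_d)=\max\{\dim E_1+\dots+\dim E_d-(d-1),\,0\}.
\end{equation}
For fractals, general position is usually arranged by moving the sets at random. Kahane \cite{Kah} and Mattila proved formulae of this type in Euclidean space; see the survey \cite{Mat}, and \cite{PST} for recent progress. Donoven and Falconer \cite{DF} proved them for subsets of the $m$-ary Cantor space under a random isometry. Such theorems say nothing about any particular transformation.

Furstenberg \cite{Fur} proposed that a change of base should do the work of randomness. One half of this is known. For closed sets invariant under multiplication by independent integers, the right side of \eqref{codim} is an upper bound for all affine images, by Shmerkin \cite{Shm} and Wu \cite{Wu} when $d=2$ and by Corso and Shmerkin \cite{CS} in general. Much less is known about lower bounds. The standard test is the question of Erd\H{o}s, Graham, Ruzsa and Straus \cite{EGRS}, now known as Graham's conjecture, whether infinitely many integers have only digits less than $p/2$ in each of the bases $p=3,5,7$. Equivalently, is $\binom{2n}{n}$ infinitely often coprime to $105$?

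Closed invariant sets have gaps and may simply miss each other. We show that once digit conditions are imposed statistically, so that they may fail on a set of places of density zero, formula \eqref{codim} holds without exception.

Let $d\geq1$ and let $p_1,\dots,p_d\geq2$ be integers with $\log p_i/\log p_j$ irrational for $i\neq j$. Let $\mu_i$ be an ergodic invariant probability measure for $y\mapsto p_iy$ on $\T=\R/\Z$, with entropy $h(\mu_i)$, and put
\[
s_i=h(\mu_i)/\log p_i,\qquad s=s_1+\dots+s_d-(d-1),\qquad s^+=\max\{s,0\}.
\]
Let $G_i$ be the set of $y\in\R$ such that $\frac1a\sum_{l<a}\delta_{p_i^ly}\to\mu_i$ weakly on $\T$. Then $\dim_H G_i=s_i$, see \cite{Bow}. To treat integers, let $W$ be the Kantorovich metric on probability measures on $\T$, that is, the largest difference between the integrals of a $1$-Lipschitz function. Write $\cN(X,\epsilon)$ for the number of integers $0\leq M<X$ such that
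\[
W\Big(\frac1a\sum_{l=1}^{a}\delta_{M/p_i^l},\ \mu_i\Big)<\epsilon,\quad\text{where } a=\lfloor\log X/\log p_i\rfloor,\quad\text{for every } i.
\]
The following statement collects our results; $\dim_H$ and $\dim_P$ are Hausdorff and packing dimension.

\begin{thm}\label{main}
Let $g_1,\dots,g_d$ be real $C^1$ functions with non-vanishing derivatives on an open interval $V$, and let $E=\{x\in V: g_i(x)\in G_i\text{ for all }i\}$. Then:
\begin{itemize}
\item[$(i)$] $\dim_P E\leq s^+$;
\item[$(ii)$] if $s>0$ then $\dim_H E\geq s$, so that $\dim_H E=\dim_P E=s$;
\item[$(iii)$] if $s>0$ and $\eta>0$ then, for every sufficiently small $\epsilon>0$ and all large $X$,
\[X^{s-\eta}\leq\cN(X,\epsilon)\leq X^{s+\eta}.\]
\end{itemize}
\end{thm}

For example, take the numbers whose binary digits look like independent tosses of a coin with probabilities $\frac14,\frac34$, and whose ternary digits look like fair choices between $0$ and $2$. They form a set of dimension $0.811\ldots+0.630\ldots-1=0.442\ldots$.

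Part (i) is a variant of the results of \cite{Shm,Wu,CS}. We prove it afresh because we need a uniform version. The main new assertions are (ii) and the lower bound in (iii). The closest earlier case of (ii) known to us has all but one of the $\mu_i$ equal to Lebesgue measure; for affine $g_i$ this follows from the normality theorems of Host \cite{Hos} and Hochman and Shmerkin \cite{HS}.

We give two applications. Corollary \ref{graham} shows that for every $\epsilon>0$ and all large $X$ there are at least $X^{0.0259}$ integers $n<X$ for which the part of $\binom{2n}{n}$ composed of $3$, $5$ and $7$ is at most $n^\epsilon$. Infinitely many such $n$ were known to exist with $3,5,7$ replaced by sufficiently large primes, by Croot, Mousavi and Schmidt \cite{CMS} and Bloom and Croot \cite{BC}; see also Yu \cite{Yu} for conditional results. We reach all sets of primes with $s>0$, which is the range predicted by the usual heuristic \cite{Pom}. We do not prove Graham's conjecture itself. Corollary \ref{orbits} shows that Furstenberg's conjectured lower bound for the dimensions of orbit closures cannot be improved.

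The idea is to choose the digits of $x$ in an auxiliary base, one after another, and to follow the effect on the other bases as a walk on $\T^d$. In Section 2 we show that any such walk that keeps branching has full entropy dimension. This uses the multiscale analysis of repeated convolutions from Hochman \cite{Hoc}, and conditionally independent copies as in the entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao}. An extremal walk then gives the upper bound. For the lower bound, the blowing-up phenomenon \cite{Mar} shows that all but exponentially few points of $\T^d$ admit many suitable blocks of digits. We design a walk that looks only one block ahead, and this short-sightedness forces it to visit the remaining points rarely.

We now fix notation. Choose a prime $b>\max p_i$. From here on logarithms and Shannon entropies $H$ are to base $b$. Fix $\Lambda>1$ and let $U=\{u\in\R^d:\Lambda^{-1}\leq|u_i|\leq\Lambda\text{ for all }i\}$. Constants $C$ and $O(1)$ depend only on the $p_i$, $b$ and $\Lambda$ unless indicated. For $n\in\Z$, $k\geq0$ and $u\in U$ put
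\[
a_i(n)=\lfloor n/\log p_i\rfloor,\qquad A_{n,k}=\mathrm{diag}\big(p_i^{a_i(n+k)-a_i(n)}\big),\qquad v(n)=v_u(n)=\big(u_ip_i^{a_i(n)}b^{-n}\big)_{i=1}^d .
\]
The $a_i$ are strictly increasing, the vectors $v(n)$ are bounded, and $A_{n,k}v(n)=b^kv(n+k)$. Let $\cQ_{n,k}$ be the grid partition of $\T^d$ into half-open \emph{cells} with sides $p_i^{a_i(n)-a_i(n+k)}\asymp b^{-k}$. The map $A_{n,k}$ takes each of these bijectively onto $\T^d$, and takes cells of $\cQ_{n,k+j}$ onto cells of $\cQ_{n+k,j}$.

Write $\|\cdot\|$ for the distance to the nearest integer. For $z,z'\in\T^d$ let
\[
D_k(z)=\max_i W\Big(\frac1{a_i(k)}\sum_{l<a_i(k)}\delta_{p_i^lz_i},\ \mu_i\Big),\qquad
\rho_k(z,z')=\max_i\frac1{a_i(k)}\sum_{l<a_i(k)}\|p_i^l(z_i-z_i')\|,
\]
where $l\geq0$. Then $D_k\leq1$, the metric $\rho_k$ is translation invariant, and
\begin{equation}\label{stab}
|D_k(z)-D_k(z')|\leq\rho_k(z,z'),\qquad \rho_k(z,z')=O(1/k)\ \text{ if }|z-z'|=O(b^{-k}).
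\end{equation}
Cutting orbits into $J$ pieces gives, for every $n$,
\begin{equation}\label{convex}
D_{Jk}(z)\leq\frac1J\sum_{l<J}D_k(A_{n,lk}z)+O(1/k).
\end{equation}
The quantity to be estimated is
\[
\cN_k(\epsilon;u,n,z)=\#\big\{M\in\Z:\ 0\leq M<b^k,\ \ D_k\big(z+Mb^{-k}v_u(n)\big)<\epsilon\big\}.
\]

\section{Walks on the Torus: Entropy}

A \emph{walk} of length $N$ consists of $u\in U$, $n_0\in\Z$, $z\in\T^d$, and random digits $m_{n_0},\dots,m_{n_0+N-1}$ in $\{0,\dots,b-1\}$ with any joint distribution. We put $m_n=0$ for later $n$. Define
\[
M_{n,k}=\sum_{l<k}m_{n+l}b^{k-1-l},\qquad z_{n_0}=z,\qquad z_{n+1}=A_{n,1}z_n+m_nv(n+1),
\]
so that
\begin{equation}\label{step}
z_{n+k}=A_{n,k}z_n+M_{n,k}v(n+k).
\end{equation}
The digits before $m_n$ are the \emph{past} at time $n$; they determine $z_n$. Let $Q_{n,k}$ be the random cell of $\cQ_{n,k}$ that contains $z_n$. A translate of a cell meets at most $2^d$ cells, so by \eqref{step}:
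\begin{equation}\label{carry}
\begin{gathered}
\text{given $M_{n,k}$ and $Q_{n,k}$, each of $Q_{n,k+j}$ and $Q_{n+k,j}$}\\
\text{determines the other up to $2^d$ possibilities.}
\end{gathered}
\end{equation}

Throughout this section we consider a sequence of walks with $N\to\infty$; all their data may vary. If $f_n$ is a bounded quantity attached to each walk and each time, $\av{f_n}$ denotes the limit of $\frac1N\sum_{n_0\leq n<n_0+N}f_n$ along a fixed free ultrafilter. This average is linear and monotone, and $\av{f_{n+1}}=\av{f_n}$.

\begin{lem}\label{rates}
The limits
\[
h=\lim_{k\to\infty}\tfrac1k\av{H(M_{n,k}\mid Q_{n,k})},\qquad \alpha=\lim_{k\to\infty}\tfrac1k\av{H(Q_{n,k})}
\]
exist, and $\av{H(M_{n,k}\mid Q_{n,k+j})}=hk+o(k+j)$ as $k,j\to\infty$.
\end{lem}

\begin{proof}
By \eqref{carry},
\begin{align*}
H(M_{n,k+j}\mid Q_{n,k+j})&\leq H(M_{n,k}\mid Q_{n,k+j})+H(M_{n+k,j}\mid Q_{n+k,j})+d,\\
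H(M_{n,k+j},Q_{n,k+j})&\leq H(M_{n,k},Q_{n,k})+H(M_{n+k,j},Q_{n+k,j})+d.
\end{align*}
Also $H(M_{n,k}\mid Q_{n,k+j})\leq H(M_{n,k}\mid Q_{n,k})$. Hence $\av{H(M_{n,k}\mid Q_{n,k})}$ and $\av{H(M_{n,k},Q_{n,k})}$ are subadditive in $k$ up to a constant. Their difference is $\av{H(Q_{n,k})}$, so both limits exist. The first and third inequalities give the last claim.
\end{proof}

The independence of the bases is used only in the next lemma. Put $R=(d+1)^2$. Call the time $n$ \emph{$j$-resonant} if $\|q\cdot v(n)\|\leq b^{-(R-d)j}$ for some $q\in\Z^d$ with $0<|q|_\infty\leq b^j$.

\begin{lem}\label{res}
$(a)$ $\av{\mathbf 1\{n\text{ is $j$-resonant}\}}\to0$ as $j\to\infty$.

$(b)$ If $n$ is not $j$-resonant and $T\geq b^{Rj}$, then each cell of $\cQ_{n,j}$ contains $Sv(n)$ for at most $CTb^{-dj}$ integers $0\leq S<T$.
\end{lem}

\begin{proof}
(a) Write $\{\cdot\}$ for fractional part. Then $v(n)=F_u(n\omega)$, where $\omega=(1/\log p_i)_i\in\T^d$ and $F_u(\theta)=(u_ip_i^{-\{\theta_i\}})_i$. Let $\Theta$ be the closed subgroup generated by $\omega$. Each $\omega_i$ is irrational, so $\Theta$ projects onto every coordinate circle. The tangent space of $\Theta$ is a rational subspace, and so it contains a rational vector $\xi$ with no zero coordinate. The numbers $\lambda_i=\xi_i\ln p_i$ are non-zero, and they are distinct by multiplicative independence.

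Fix $u\in U$, $\theta\in\Theta$ and integers $q_0$ and $q\neq0$. The interval $0\leq t\leq1$ splits into $O(1)$ pieces, on each of which $q_0+q\cdot F_u(\theta+t\xi)$ agrees with a function
\[
f(t)=q_0+\sum_i c_ie^{-\lambda_it},\qquad \max_i|c_i|\geq1/C.
\]
By linear independence of the exponentials, $\sup_{[0,1]}|f|\geq1/C$. The Tur\'an--Nazarov inequality \cite{Naz} states that $\sup_{[0,1]}|f|\leq C|B|^{-d}\sup_B|f|$ for measurable $B\subset[0,1]$. Hence $\{t:|f(t)|\leq\delta\}$ has length at most $C\delta^{1/d}$. Take $\delta=2b^{-(R-d)j}$, sum over the $O(b^{(d+1)j})$ relevant pairs $(q_0,q)$, and integrate over $\theta$. We find that the closed set
\[
K_u=\{\theta\in\Theta:\ \|q\cdot F_u(\theta)\|\leq\delta\text{ for some }0<|q|_\infty\leq b^j,\text{ or some }\theta_i=0\}
\]
has Haar measure at most $Cb^{(d+1)j-(R-d)j/d}=Cb^{-j/d}$.

Let $u^*$ be the ultrafilter limit of the vectors $u$ of the walks. Once $u$ is close enough to $u^*$, every $j$-resonant $n$ has $n\omega\in K_{u^*}$. The rotation by $\omega$ is uniquely ergodic on $\Theta$, so the average in (a) is at most $Cb^{-j/d}$.

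(b) Using Fej\'er kernels, majorise the indicator function of the cell by a trigonometric polynomial with frequencies $|q|_\infty\leq b^j$ and coefficients $O(b^{-dj})$. Summing geometric series bounds the count by $Cb^{-dj}(T+b^{dj}b^{(R-d)j})$.
\end{proof}

For $L\geq1$, call a random variable \emph{$L$-spread} if it lies in each closed interval of length $b^{-L}$ with probability at most $1-1/(2L)$.

\begin{lem}\label{sums}
Let $w\geq1$ be an integer, $r=b^{2w}$ and $y\in\R$. Let $\xi_1,\dots,\xi_r\in[0,1)$ be independent, at least half of them $L$-spread, and let $S=y+\sum_l\xi_l$. Then
\[
H(\lfloor S\rfloor)-H(\lfloor b^{-w}S\rfloor)\geq w-C_L,
\]
where $C_L$ depends only on $L$ and $b$.
\end{lem}

\begin{proof}
By the Kolmogorov--Rogozin inequality \cite{Rog}, $S$ lies in any unit interval with probability at most $Cb^L\sqrt{L/r}$. So $H(\lfloor S\rfloor)\geq w-O_L(1)$. The integer variable $\lfloor b^{-w}S\rfloor$ has bounded variance, and hence bounded entropy.
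\end{proof}

Let $H_{n,L}$ be the entropy of the conditional distribution of $M_{n,L}$ given the past at time $n$; it is a function of that past. We say that the sequence of walks \emph{branches} if
\[
\av{\bP(H_{n,L}\leq2)}\to0\quad\text{as }L\to\infty.
\]
If two values of $M_{n,L}$ together have conditional probability more than $1-1/L$, then $H_{n,L}\leq\log3+1\leq2$. So when $H_{n,L}>2$, no two values do.

\begin{thm}\label{rigid}
If the sequence of walks branches then $\alpha=d$.
\end{thm}

\begin{proof}
Clearly $\alpha\leq d$. Let $0<\eta<1/5$. Choose $L$ so that $\beta_n=\bP(H_{n,L}\leq2)$ satisfies $\av{\beta_n}<\eta$. Choose an integer $w\geq\max\{L,(C_L+3)/\eta\}$ and put $r=b^{2w}$. With these fixed, let $j\to\infty$ through multiples of $w$, and put $k=Rj$.

\medskip\noindent{\it Step 1: two nearly independent pairs.} For a given walk and time $n$, write $M=M_{n,k}$, $\cC=Q_{n,k}$ and $v=v(n+k)$. Let $\pi$ send a point of $\T^d$ to the lowest corner of its cell in $\cQ_{n+k,j}$. These corners form a finite group. Put
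\[
Y=\pi(A_{n,k}z_n),\qquad Y'=Y+\pi(Mv).
\]
The pair $(\cC,Y)$ carries the same information as $Q_{n,k+j}$. By \eqref{step}, $Q_{n+k,j}$ determines $Y'$ up to $2^d$ possibilities. Lemma \ref{rates} therefore gives
\begin{equation}\label{HY}
\av{H(Y\mid\cC)}=\alpha j+o(j),\qquad \av{H(Y'\mid\cC)}\leq\alpha j+o(j),\qquad \av{I(M;Y\mid\cC)}=o(j),
\end{equation}
where $I$ is mutual information. Since $(M,Y)$ and $(M,Y')$ determine each other,
\[
I(M;Y'\mid\cC)=I(M;Y\mid\cC)+H(Y'\mid\cC)-H(Y\mid\cC).
\]
Hence $\kappa_n=I(M;Y\mid\cC)+I(M;Y'\mid\cC)$ satisfies $\av{\kappa_n}=o(j)$.

\medskip\noindent{\it Step 2: going back and forth.} Conditionally on $\cC$, build a Markov chain as follows. Let $Y_0$ be distributed as $Y$. For $l=1,\dots,r$, sample $M_l$ from the law of $M$ given $Y=Y_{l-1}$, and put $Y_l'=Y_{l-1}+\pi(M_lv)$. Then sample $M_l'$ from the law of $M$ given $Y'=Y_l'$, and put $Y_l=Y_l'-\pi(M_l'v)$. By induction, each of $(Y_{l-1},M_l)$ and $(Y_l,M_l')$ is distributed as $(Y,M)$, given $\cC$. By the chain rule,
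\[
H(M_1,M_1',\dots,M_r,M_r'\mid\cC,Y_0)=rH(M\mid\cC,Y)+rH(M\mid\cC,Y')=2rH(M\mid\cC)-r\kappa_n.
\]
Put $\cE=(\cC,Y_0,M_1',\dots,M_r')$. The $M_l'$ account for at most $rH(M\mid\cC)$ of this entropy, so
\begin{equation}\label{KL}
rH(M\mid\cC)-H(M_1,\dots,M_r\mid\cE)\leq r\kappa_n.
\end{equation}
The left side is the expected relative entropy of the law of $(M_1,\dots,M_r)$ given $\cE$, with respect to the product of $r$ copies of the law of $M$ given $\cC$.

\medskip\noindent{\it Step 3: the sum has nearly full entropy.} Let $S=M_1+\dots+M_r$. We claim that
\begin{equation}\label{HS}
\av{H(S\mid\cE)}\geq(1-5\eta)k-o(j).
\end{equation}
Regard each $M_l$ as a string of $k$ digits, and let $t$ run over the multiples of $w$ in $[w,k-3w]$. Let $\cF_t$ consist of $\cE$ and the first $t$ digits of every $M_l$. With $S_t=\lfloor b^{t-k}S\rfloor$ we have $S_{t-w}=\lfloor b^{-w}S_t\rfloor$, and so
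\[
H(S\mid\cE)\geq\sum_tH(S_t\mid S_{t-w},\cF_t)=\sum_t\big(H(S_t\mid\cF_t)-H(S_{t-w}\mid\cF_t)\big).
\]
Let $\xi_l\in[0,1)$ be the fraction formed by the next $3w$ digits of $M_l$. Then $b^{t-k}S$ exceeds $y+\sum_l\xi_l$ by less than $rb^{-3w}\leq1$, where $y$ is an integer determined by $\cF_t$. For a law $P$ of $(\xi_1,\dots,\xi_r)$ put
\[
\Psi(P)=H\big(\lfloor y+\textstyle\sum_l\xi_l\rfloor\big)-H\big(\lfloor b^{-w}(y+\sum_l\xi_l)\rfloor\big)\geq0 .
\]
If $P_t$ is the law of $(\xi_1,\dots,\xi_r)$ given $\cF_t$, it follows that
\begin{equation}\label{windows}
H(S\mid\cE)\geq\sum_t\big(\bE\,\Psi(P_t)-2\big).
\end{equation}

Let $P_t^*$ be the product law whose $l$th factor is the law of $b^{-3w}M_{n+t,3w}$ given $\cC$ and given that $M_{n,t}$ equals the first $t$ digits of $M_l$. By \eqref{KL} and the chain rule for relative entropy, $\sum_t\bE\,\mathrm{KL}(P_t\|P_t^*)\leq3r\kappa_n$, as each digit is used for at most three values of $t$. These laws live on a finite set depending only on $w$. So Pinsker's inequality and the continuity of entropy give
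\[
|\Psi(P_t)-\Psi(P_t^*)|\leq1+O_w\big(\mathrm{KL}(P_t\|P_t^*)\big).
\]

The variables $\cC$ and $M_{n,t}$ are determined by the past at time $n+t$. Thus each factor of $P_t^*$ is a mixture of conditional laws given that past. If pasts with $H_{n+t,L}>2$ make up at least half of the mixture, the factor is $L$-spread, because a closed interval of length $b^{-L}$ accounts for at most two values of $M_{n+t,L}$. Since $(\cC,M_l)$ is distributed as $(\cC,M)$, Markov's inequality shows that a given factor fails to be $L$-spread with probability at most $2\beta_{n+t}$. More than half of the factors fail with probability at most $4\beta_{n+t}$. By Lemma \ref{sums},
\[
\bE\,\Psi(P_t^*)\geq(1-4\beta_{n+t})w-C_L.
\]
Substituting in \eqref{windows} and averaging over $n$,
\[
\av{H(S\mid\cE)}\geq(k/w-3)\big((1-4\eta)w-C_L-3\big)-O_w\big(\av{\kappa_n}\big).
\]
This gives \eqref{HS}, by the choice of $w$.

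\medskip\noindent{\it Step 4: return to the torus.} We have $Y_r=Y_0+\sum_l\pi(M_lv)-\sum_l\pi(M_l'v)$. So, given $\cE$, the point $Y_r$ determines $\pi(Sv)$ up to $r^d$ possibilities. If $n+k$ is not $j$-resonant then, by Lemma \ref{res}(b), $\pi(Sv)$ determines $S\in[0,rb^k)$ up to $Crb^{k-dj}$ possibilities. For such $n$,
\[
H(Y\mid\cC)=H(Y_r\mid\cC)\geq H(Y_r\mid\cE)\geq H(S\mid\cE)-k+dj-O_w(1).
\]
The right side never exceeds $dj+O_w(1)$, so by Lemma \ref{res}(a) the other times affect its average by only $o(j)$. Now \eqref{HY} and \eqref{HS} give $\alpha\geq d-5R\eta$, and $\eta$ was arbitrary.
\end{proof}

\section{Counting Estimate: Upper Bound}

We first record the consequences of ergodicity that we need.

\begin{lem}\label{typical}
Let $\eta>0$. For every large $k$ there is an open set $O_k=O_k(\eta)\subset\T^d$ such that:
\begin{itemize}
\item[$(a)$] $D_k<\eta$ on $O_k$;
\item[$(b)$] $O_k$ is covered by $b^{(s+d-1+\eta)k}$ cubes of side $b^{-k}$, and has Lebesgue measure at least $b^{(s-1-\eta)k}$;
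\item[$(c)$] there is $\epsilon>0$, depending on $\eta$ and $k$, such that if $N$ is large and $D_N(z)<\epsilon$ then, for every $n$, we have $A_{n,l}z\in O_k$ for all but $\eta N$ of the integers $0\leq l<N$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\eta'$ be a small multiple of $\eta$, and write $a=a_i(k)$. Consider the $p_i$-adic intervals of length $p_i^{-a}$ that have $\mu_i$-measure between $p_i^{-a(s_i+\eta')}$ and $p_i^{-a(s_i-\eta')}$, and that contain a point whose $a$-step empirical measure is within $\eta'$ of $\mu_i$. By the Birkhoff and Shannon--McMillan--Breiman theorems, their union has $\mu_i$-measure more than $1-\eta'$ when $k$ is large. Let $O_{k,i}$ be the open $p_i^{-a}$-neighbourhood of this union, and put $O_k=\prod_iO_{k,i}$. Then (a) follows from \eqref{stab}, and (b) from counting the intervals.

Since $O_{k,i}$ is open, every measure close enough to $\mu_i$ gives it mass more than $1-\eta'$. The exponents $a_i(n+l)-a_i(n)$ for $0\leq l<N$ are distinct and lie in $[0,a_i(N)]$. This gives (c).
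\end{proof}

\begin{thm}\label{upper}
For every $\eta>0$ there is $\epsilon>0$ such that, for all large $k$,
\[
\cN_k(\epsilon;u,n,z)\leq b^{(s^++\eta)k}\qquad\text{for all }u\in U,\ n\in\Z,\ z\in\T^d.
\]
\end{thm}

\begin{proof}
Let
\[
\gamma=\lim_{\epsilon\to0}\ \limsup_{k\to\infty}\ \frac1k\log\sup_{u,n,z}\cN_k(\epsilon;u,n,z).
\]
We must show that if $\gamma>0$ then $\gamma\leq s$. Choose a sequence of walks, with $N\to\infty$ and $\epsilon_N\to0$, in which $M_{n_0,N}$ is uniformly distributed over the integers counted by $\cN_N(\epsilon_N;u,n_0,z)\geq b^{(\gamma-o(1))N}$. By the chain rule,
\begin{equation}\label{gam}
\av{\bE H_{n,k}}\geq\gamma k\quad\text{for every }k.
\end{equation}
Since the past determines $Q_{n,k}$, it follows that $h\geq\gamma$.

Put $y_n=A_{n_0,n-n_0}\big(z+M_{n_0,N}b^{-N}v(n_0)\big)$, so that
\begin{equation}\label{yn}
y_n=z_n+M_{n,k}b^{-k}v(n)+O(b^{-k}).
\end{equation}
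Given $\delta>0$, choose $0<\eta<\delta$ so that $\sup\cN_k(2\eta;\cdot)\leq b^{(\gamma+\delta)k}$ for large $k$. Let $O_k=O_k(\eta)$. By Lemma \ref{typical}(c), $\av{\bP(y_n\notin O_k)}\leq\delta$.

If $y_n\in O_k$ and $k$ is large then, by \eqref{stab} and \eqref{yn}, $M_{n,k}$ is one of the integers counted by $\cN_k(2\eta;u,n,z_n)$. Hence
\[
H_{n,k}\leq(\gamma+\delta)k+1+k\,\bP(y_n\notin O_k\mid\text{past}).
\]
By \eqref{gam}, the difference between the two sides has average at most $2\delta k+1$. It is at least $\gamma k-2$ when $H_{n,k}\leq2$. So $\limsup_k\av{\bP(H_{n,k}\leq2)}\leq2\delta/\gamma$. As $\delta$ is arbitrary, the walks branch, and $\alpha=d$ by Theorem \ref{rigid}.

On the other hand, if $y_n\in O_k$ then, by \eqref{yn} and Lemma \ref{typical}(b), the cell $Q_{n,k}$ has at most $Cb^{(s+d-1+\delta)k}$ possible values for each value of $M_{n,k}$. Therefore
\[
\av{H(M_{n,k},Q_{n,k})}\leq k+(s+d-1+\delta)k+d\delta k+O(1).
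\]
Thus $h+\alpha\leq s+d$, and $\gamma\leq h\leq s$.
\end{proof}

\section{Counting Estimate: Lower Bound}

In this section $s>0$. We first show that most points $z$ admit about the expected number of blocks.

\begin{lem}\label{good}
Let $0<\epsilon<s$. There is $c>0$ such that the following holds for all large $k$, all $u\in U$ and all $n\in\Z$. The cells of $\cQ_{n,k}$ can be labelled \emph{good} or \emph{bad} so that the bad cells have total measure at most $2b^{-ck}$, and for each good cell $Q$ there is a set $\cM_Q$ of at least $b^{(s-\epsilon)k}$ integers in $[0,b^k)$ with
\[
D_k\big(z+Mb^{-k}v(n)\big)<4\epsilon\qquad\text{for all }z\in Q,\ M\in\cM_Q.
\]
\end{lem}

\begin{proof}
Let $z$ be uniformly distributed on $\T^d$. The first $a_i(k)$ base $p_i$ digits of each $z_i$, and the $d$ remaining tails, are $O(k)$ independent variables. Changing one of them moves $z$ by at most $2/k$ in the metric $\rho_k$. McDiarmid's bounded difference inequality \cite{McD} therefore provides $c=c(\epsilon)>0$ such that
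\begin{equation}\label{conc}
\bP\big(|f-\bE f|\geq\epsilon\big)\leq2b^{-ck}
\end{equation}
for every $f$ that is $1$-Lipschitz with respect to $\rho_k$.

Let $\eta=\min\{c/3,\epsilon/2\}$. By Theorem \ref{upper} there is $\epsilon'\leq\epsilon$ such that $\cN(z)=\cN_k(\epsilon';u,n,z)$ is at most $b^{(s+\eta)k}$ for large $k$. By Lemma \ref{typical}(a) and (b),
\[
\int_{\T^d}\cN(z)\,dz=b^k\,\big|\{D_k<\epsilon'\}\big|\geq b^{(s-\eta)k}.
\]
So $\Gamma=\{z:\cN(z)\geq\frac12b^{(s-\eta)k}\}$ has measure at least $\frac12b^{-2\eta k}>2b^{-ck}$. Apply \eqref{conc} to $f(z)=\rho_k(z,\Gamma)$. Since $f$ vanishes on $\Gamma$ we get $\bE f<\epsilon$, and hence $f<2\epsilon$ outside a set of measure $2b^{-ck}$.

Call a cell $Q$ good if it contains a point within $\rho_k$-distance $2\epsilon$ of some $z'\in\Gamma$, and let $\cM_Q$ be the set counted by $\cN(z')$. The required bound follows from \eqref{stab} and the translation invariance of $\rho_k$.
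\end{proof}

The lemma says nothing about a prescribed starting point, which could lead only to bad cells. Theorem \ref{rigid} shows that this does not happen often.

\begin{thm}\label{lower}
Let $s>0$. For every $\epsilon>0$ and all large $N$,
\[
\cN_N(\epsilon;u,n_0,z)\geq b^{(s-\epsilon)N}\qquad\text{for all }u\in U,\ n_0\in\Z,\ z\in\T^d.
\]
\end{thm}

\begin{proof}
We may assume $\epsilon<s$. Take $c$ from Lemma \ref{good} and fix a large $k$. For bad cells $Q$, let $\cM_Q$ consist of all the integers in $[0,b^k)$. Given $u,n_0,z$, define a walk of length $N=Jk$ by the following rule. At each \emph{block time} $n=n_0+lk$, given the past, choose $M_{n,k}$ uniformly from $\cM_{Q_{n,k}}$.

We claim that when $J$ is large the expected proportion of block times at which $Q_{n,k}$ is bad is less than $\epsilon/2$, uniformly in $u,n_0,z$. Otherwise there is a sequence of such walks, with $J\to\infty$, for which
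\begin{equation}\label{contra}
\av{\bP(Q_{n,k}\text{ is bad})}'\geq\epsilon/2,
\end{equation}
where $\av{\cdot}'$ is the average over block times only. Any $2k$ consecutive digits include a whole block. So $H_{n,L}\geq(s-\epsilon)k>2$ for $L\geq2k$, except near the end of the walk. Thus the sequence branches. By Theorem \ref{rigid}, the non-negative quantities
\[
\Delta_{n,j}=\log\#\cQ_{n,j}-H(Q_{n,j})
\]
satisfy $\av{\Delta_{n,j}}'\leq k\av{\Delta_{n,j}}=o(j)$ as $j\to\infty$.

At a block time, $M_{n,k}$ is independent of $z_n$ given $Q_{n,k}$. This is where we use that the walk looks only one block ahead. With \eqref{carry} it gives
\[
H(Q_{n,k+j})=H(Q_{n,k})+H(Q_{n,k+j}\mid Q_{n,k},M_{n,k})\leq H(Q_{n,k})+H(Q_{n+k,j})+d.
\]
Since $\#\cQ_{n,k+j}=\#\cQ_{n,k}\cdot\#\cQ_{n+k,j}$, this says that $\Delta_{n,k+j}\geq\Delta_{n,k}+\Delta_{n+k,j}-d$. Iterating and averaging,
\[
\av{\Delta_{n,lk}}'\geq l\,\big(\av{\Delta_{n,k}}'-d\big)\quad\text{for all }l\geq1.
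\]
The left side is $o(l)$, so $\av{\Delta_{n,k}}'\leq d$. But at most a proportion $2b^{-ck}$ of the cells are bad, whence
\[
\Delta_{n,k}\geq(ck-1)\,\bP(Q_{n,k}\text{ is bad})-1.
\]
The left side of \eqref{contra} is therefore at most $(d+1)/(ck-1)$. This is a contradiction if $k$ was chosen large enough, and the claim follows.

By Markov's inequality, with probability at least $\frac12$ no more than $\epsilon J$ of the block times have bad cells. In that case \eqref{stab}, \eqref{convex}, \eqref{yn} and Lemma \ref{good} give
\[
D_N\big(z+M_{n_0,N}b^{-N}v(n_0)\big)\leq4\epsilon+\epsilon+O(1/k)<6\epsilon.
\]
No value of $M_{n_0,N}$ has probability more than $b^{-(s-\epsilon)N}$. Hence $\cN_N(6\epsilon;u,n_0,z)\geq\frac12b^{(s-\epsilon)N}$ for large multiples $N$ of $k$. Appending fewer than $k$ zero digits gives $\cN_N(7\epsilon;u,n_0,z)\geq b^{(s-7\epsilon)N}$ for all large $N$. Finally replace $\epsilon$ by $\epsilon/7$.
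\end{proof}

\section{Dimensions of Intersections}

\begin{proof}[Proof of Theorem \ref{main}]
For (i) and (ii) it suffices to work in a closed $b$-adic subinterval of $V$. Choose $\Lambda$ so that $g'=(g_1',\dots,g_d')$ takes values in $U$ there. Put $\Phi_n(x)=(p_i^{a_i(n)}g_i(x))_i\in\T^d$, so that $\Phi_{n+k}=A_{n,k}\Phi_n$. A $b$-adic interval of length $b^{-n}$ will be said to have \emph{level} $n$.

Suppose that $y$ is the left endpoint of a level $n$ interval and that $x$ lies in its $M$th subinterval of level $n+k$, counting from $0$. By the uniform continuity of $g'$, there is $n(k)$ such that for $n\geq n(k)$,
\begin{equation}\label{lin}
\Phi_n(x)=\Phi_n(y)+Mb^{-k}v_{g'(y)}(n)+O(b^{-k}).
\end{equation}

(i) Let $\eta>0$, take $\epsilon$ from Theorem \ref{upper}, fix a large $k>1/\eta$, and let $O_k=O_k(\min\{\eta,\epsilon/2\})$. If $x\in E$ then $D_N(\Phi_0(x))\to0$. By Lemma \ref{typical}(c), $E$ is contained in the union of the sets $E_{N_0}$, where $x\in E_{N_0}$ means that for every $N\geq N_0$ at most $\eta N$ of the times $0\leq n<N$ have $\Phi_n(x)\notin O_k$.

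For such $x$ and $N$, some residue class modulo $k$ contains at most $\eta N/k$ of these exceptional times. There are $O_k(2^{N/k})$ ways to choose the class and its exceptional times. At an exceptional time $n$ there are $b^k$ choices for the next $k$ digits of $x$. At any other time $n\geq n(k)$ there are at most $b^{(s^++\eta)k}$, by \eqref{stab}, \eqref{lin} and Theorem \ref{upper}. So $E_{N_0}$ meets $O_k(b^{(s^++3\eta)N})$ intervals of level $N$, and has upper box dimension at most $s^++3\eta$. This proves (i).

(ii) By \eqref{stab}, \eqref{lin} and Theorem \ref{lower}, there are integers $k_l\to\infty$ with the following property. Every interval of level $n\geq n(k_l)$ contains at least $b^{(s-1/l)k_l}$ closed intervals of level $n+k_l$ on which $D_{k_l}\circ\Phi_n<2/l$. Choose $n_l\geq\max\{n(k_l),lk_l\}$ so that $n_{l+1}-n_l$ is a positive multiple of $k_l$. Starting from one interval of level $n_1$, repeatedly replace each interval by these subintervals, in steps of $k_l$ between levels $n_l$ and $n_{l+1}$.

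For $x$ in the resulting compact set, the orbit of $g_i(x)$ is cut into blocks whose empirical measures tend to $\mu_i$ and whose lengths are negligible compared with their positions. Hence $x\in E$. Dividing mass equally at every step gives a probability measure on this set for which intervals of level $n$ have mass at most $b^{-sn+o(n)}$. The mass distribution principle gives $\dim_H E\geq s$.

(iii) Take $u=(1,\dots,1)$, $n=-N$ and $z=0$. As $a_i(-N)=-a_i(N)-1$,
\[
z+Mb^{-N}v(-N)=\big(M/p_i^{a_i(N)+1}\big)_i .
\]
If $|N-\log X|\leq1$, the empirical measures in the definition of $D_N$ at this point are within $O(1/N)$ of those in the definition of $\cN(X,\epsilon)$. Apply Theorem \ref{upper} with $N=\lceil\log X\rceil$ and Theorem \ref{lower} with $N=\lfloor\log X\rfloor$.
\end{proof}

We turn to the two applications.

\begin{cor}\label{graham}
Let $p_1,\dots,p_d$ be distinct odd primes such that
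\[
s=\sum_{i=1}^d\frac{\log((p_i+1)/2)}{\log p_i}-(d-1)>0,
\]
and let $\epsilon>0$. For all large $X$ there are at least $X^{s-\epsilon}$ integers $n<X$ such that the largest divisor of $\binom{2n}{n}$ composed of $p_1,\dots,p_d$ is at most $n^\epsilon$. For the primes $3,5,7$ we have $s=0.02595\ldots$.
\end{cor}

\begin{proof}
We may assume $\epsilon<s/4$. Let $\mu_i$ be the Bernoulli measure with digits uniformly distributed in $\{0,\dots,(p_i-1)/2\}$. It has no atoms and is carried by $[0,\frac12]$, so the closed arc $[\frac12,1]$ is null. By Legendre's formula, the exponent of $p_i$ in $\binom{2n}{n}$ is the number of $l\geq1$ with $\{n/p_i^l\}\geq\frac12$. Hence, for small enough $\epsilon'$ and large $X$, the divisor in question is at most $X^{\epsilon s/2}$ for every $n$ counted by $\cN(X,\epsilon')$. By Theorem \ref{main}(iii) there are at least $X^{s-\epsilon/2}$ such $n$. Discard those with $n<X^{s/2}$.
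\end{proof}

Write $K_p(x)$ for the closure of $\{p^lx:l\geq0\}$ in $\T$. Furstenberg \cite{Fur} conjectured that $\dim_H K_{p_1}(x)+\dim_H K_{p_2}(x)\geq1$ for every irrational $x$. The case $d=2$ of the next result shows that no stronger relation between these two dimensions holds, in the sense that any pair of upper bounds with sum greater than $1$ can be met.

\begin{cor}\label{orbits}
Let $t_1,\dots,t_d\in(0,1]$ with $t=t_1+\dots+t_d-(d-1)>0$. Then
\[
\dim_H\{x\in[0,1]:\ \dim_H K_{p_i}(x)\leq t_i\text{ for all }i\}\geq t.
\]
\end{cor}

\begin{proof}
Choose Bernoulli measures with $s_i<t_i$ and with $s>0$ as close to $t$ as we like. Apply Theorem \ref{upper} to each base separately, with $d=1$, $u=1$ and $n=z=0$. For all small $\epsilon$ and large $N$, it shows that the points of $\T$ whose $a_i(N)$-step empirical measure is within $\epsilon/2$ of $\mu_i$ are covered by $b^{t_iN}$ intervals of length $b^{-N}$.

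Now repeat the construction in the proof of Theorem \ref{main}(ii) with $g_i(x)=x$, starting from $[0,1]$ and using one large step $k$ throughout. This gives a set of dimension at least $s-\epsilon$ on which $D_k\circ\Phi_{lk}<\epsilon/4$ for all $l\geq0$. For $x$ in this set, every sufficiently long segment of the $p_i$-orbit of $x$ has empirical measure within $\epsilon/2$ of $\mu_i$. By continuity the same holds for the points of $K_{p_i}(x)$, so this set has dimension at most $t_i$. Let $\epsilon\to0$ and $s\to t$.
\end{proof}

The independence of the bases cannot be dropped from Theorem \ref{main}. If $p_1=p_2$ and $g_1=g_2$, then $E$ is empty whenever $\mu_1\neq\mu_2$.

\end{document}
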